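# The Noether inequality for one basic class, and the limits of surgery on null-homologous tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Fintushel–Stern conjecture that a simply connected 4-manifold of simple type with one Seiberg–Witten basic class satisfies $c_1^2\ge\chi_h-3$. Earlier proofs assume a conjectural description of the compactified moduli space of $SO(3)$ monopoles; ours uses no gluing theory for that space. We then construct an invariant of surgery on null-homologous tori. It shows that the smooth structures on $K3$ fall into infinitely many classes under such surgeries, answering a question of Stern.

## 1. Introduction

For a closed, connected, oriented, smooth 4-manifold $X$, put
$$\chi=\tfrac14(\chi_{\rm top}+\sigma),\qquad c=2\chi_{\rm top}+3\sigma ,$$
so that $c-\sigma=8\chi$. Call $X$ *admissible* if $b^+\ge2$ and $\chi$ is a positive integer.

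For a spin$^c$ structure $s$, write $K_s=c_1(s)$ and $d(s)=(K_s^2-c)/4$. Let $\mathcal B_s\simeq T^{b_1}\times\mathbb{CP}^\infty$ be the space of irreducible Seiberg–Witten configurations modulo gauge. We call $s$ *basic* if the class of its moduli space in $H_{d(s)}(\mathcal B_s)$ is nonzero. The manifold has *simple type* if $d(s)=0$ for every basic $s$.

Fix a spin$^c$ structure $s_*$ and set $\varepsilon(s_*+x)=(-1)^{x^2}$. The series
$$S_X(h)=\sum_{d(s)=0}\varepsilon(s)\,SW_X(s)\exp\langle K_s,h\rangle,\qquad h\in H_2(X;\mathbb R),$$
is well defined up to sign. Let $\operatorname{ord}S_X$ be its order of vanishing at $0$.

### Previous results

**Geography.** Fintushel and Stern studied manifolds with one basic class up to sign in [FS1, FS3]. They conjectured that all of them satisfy $c\ge\chi-3$. Symplectic examples attain equality and fill the region from that line to the Noether line [FPS].

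Mariño, Moore and Peradze [MMP] conjectured more generally that $\operatorname{ord}S_X\ge\chi-c-2$ whenever $X$ has simple type. The best previous results, both for $b_1=0$, are conditional.

* Feehan, Kronheimer, Leness and Mrowka [FKLM] treated *abundant* manifolds, those for which the orthogonal complement of the basic classes contains a hyperbolic plane. They assumed a multiplicity conjecture for $SO(3)$ monopoles [FKLM, Conjecture 3.1].
* Feehan and Leness [FL3] removed abundance, assuming a hypothesis on gluing maps for $SO(3)$ monopoles.

**Surgery.** Knot surgery [FS2], which underlies the nonsymplectic examples of [FS3], is a sequence of surgeries on null-homologous tori. Here *surgery* means removing $T^2\times D^2$ and regluing it by any diffeomorphism of the boundary.

Stern asked whether homeomorphic simply connected 4-manifolds are always related by torus surgeries. He also asked whether surgery on an essential torus can be replaced by a sequence of surgeries on null-homologous tori [S, Problems 12 and 13]. Baykur and Sunukjian [BS] answered the first question affirmatively. Stern expected a negative answer to the second. I know of no earlier obstruction that applies to homeomorphic manifolds.

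### New results

**Theorem 1.** *Let $X$ be admissible and of simple type, with $H_1(X;\mathbb Z)=0$. If $X$ has a basic class, then it has at least $\min\{2\chi-1,\ \chi-c-1\}$ of them, without identifying $K$ and $-K$. In particular, if $X$ has one basic class up to sign, then*
$$c\ge\chi-3 .$$

Symplectic manifolds with $b^+>1$ have simple type [T], so for them that assumption is automatic. The elliptic surface $E(n)$ has exactly $\chi-c-1$ basic classes.

**Theorem 2.** *Let $X$ be admissible and of simple type.*

*(a) If $X$ is abundant, then $\operatorname{ord}S_X\ge\chi-c-2$.*

*(b) If $\chi\ge2$, then $\operatorname{ord}S_X\ge\chi-c-6\sqrt\chi-3$.*

For admissible $X$ with $b_1=0$, define
$$\tau(X)=\frac{1}{|H_1(X;\mathbb Z)|}\cdot\big(\text{the sum of the Taylor terms of }S_X\text{ of degree}<\chi-c\big).$$

**Theorem 3.** *Let $X$ be admissible with $b_1(X)=0$. Let $X'$ be obtained by surgery on disjoint tori, each zero in $H_2(X;\mathbb Q)$, and suppose $b_1(X')=0$. Then $\tau(X')=\pm\tau(X)$ under the natural isometry $H_2(X;\mathbb Q)\cong H_2(X';\mathbb Q)$.*

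Theorem 3 assumes neither simple type nor abundance. Its range of degrees is optimal: knot surgery on $E(n)$ with a trefoil changes the term of degree $\chi-c$.

**Corollary 4.** *Let $E(n)_q$ be the logarithmic transform of $E(n)$ of multiplicity $q$.*

*(a) For each $n\ge2$, the manifolds $E(n)_q$ with $q=1,3,5,\dots$ are homeomorphic, but no two are related by a sequence of surgeries on null-homologous tori.*

*(b) For $k\ge1$, no such sequence relates $K3\,\#\,k\overline{\mathbb{CP}}{}^2$ to the homeomorphic manifold $3\mathbb{CP}^2\#(19+k)\overline{\mathbb{CP}}{}^2$.*

*The intermediate manifolds may have arbitrary fundamental groups.*

We do not prove Witten's conjecture, or the exact bound of Theorem 2(a) for non-abundant manifolds.

### Method

We use the $SO(3)$-monopole cobordism of Pidstrigach–Tyurin [PT] and Feehan–Leness [FL1, FL2]. The dimension count behind Theorem 2(a) comes from [FKLM, FL3]. The obstacle identified in [FKLM] is that a non-basic spin$^c$ structure can have solutions deep in the Uhlenbeck compactification. One must show that they contribute zero.

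We do this without describing their neighborhoods. We introduce a space of perturbations so large that every non-basic moduli space becomes null-homologous in a finite-dimensional family of moduli spaces. Poincaré duality then forces its contribution to vanish. For Theorem 3 we apply Theorem 2(b) to cyclic covers of large degree, where the square-root error is negligible.

### Facts from Seiberg–Witten theory

Write $SW_s(a)$ for the pairing of $a\in H^*(\mathcal B_s)$ with the moduli space, and $U$ for the generator of $H^2(\mathbb{CP}^\infty)$. Let $e$ denote the exceptional class of a blow-up. We suppress Poincaré duality.

**(F1)** The set of basic $s$ is finite and invariant under conjugation. If $T$ is an embedded torus of square zero, then $K_s\cdot T=0$ for all basic $s$.

**(F2)** (Blow-up formula; see [OS, §2].) Suppose $\hat s$ on $X\#\overline{\mathbb{CP}}{}^2$ restricts to $s$, and $d(\hat s)=d(s)-2k\ge0$. Then $SW_{\hat s}(a)=SW_s(U^ka)$.

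**(F3)** ([OS, Theorem 1.3].) Let $\Sigma$ be an embedded torus with $\Sigma^2=-1$. Suppose $K_s\cdot\Sigma=3$ and $d(s)\ge0$. Then $SW_s(a)=SW_{s+\Sigma}((U-\alpha\beta)a)$, where $\alpha,\beta\in H^1(\mathcal B_s)$ come from a symplectic basis of $H_1(\Sigma)$.

**(F4)** ([MMS].) Let $\partial M=T^3$ and $b^+(M)\ge2$. For primitive $a\in H_1(\partial M)$, let $X_a$ be the filling of $M$ by $T^2\times D^2$ with meridian $a$. Fix a spin$^c$ structure on $M$ whose Chern class vanishes on $\partial M$. With compatible homology orientations, the sum of $SW_{X_a}(s)$ over its extensions $s$ is a linear function of $a$.

## 2. The perturbed equations

In §§2–4, $X$ is admissible. Fix a spin$^c$ structure $s_0$ with spinor bundles $S^\pm$, a Hermitian bundle $E$ of rank two, and connections on $\det S^+$ and $\det E$. **Assume that $c_1(E)$ is odd on some embedded sphere.** Put
$$\Lambda=K_{s_0}+c_1(E),\qquad p_1=p_1(\mathfrak{su}(E)),$$
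$$\delta=-p_1-3\chi,\qquad n=\tfrac14(p_1+\Lambda^2-\sigma),\qquad N=\delta+n .\tag{1}$$
Then $2\delta$ is the dimension of the instanton moduli space, and $n$ is the complex index of the Dirac operator on $S^+\otimes E$.

Let $E_m$ have the same determinant as $E$, with $c_2(E_m)=c_2(E)-m$. Passing from $E$ to $E_m$ lowers $\delta$ by $4m$ and $N$ by $3m$.

No $\mathfrak{su}(E_m)$ carries a flat connection. Also $b^+>0$, and $b^+(\lambda)=2\chi+b_1(\lambda)>0$ for cohomology twisted by any nontrivial real line bundle $\lambda$. By the generic metrics theorems [DK, §4.3], [KM, §2], we can therefore fix a metric for which all anti-self-dual connections on all $\mathfrak{su}(E_m)$ are regular and have trivial stabilizer.

A *configuration* $(A,\Phi)$ consists of a unitary connection on $E_m$ with the given determinant and a section of $S^+\otimes E_m$, both of class $L^8_1$. Gauge transformations are of class $L^8_2$ and have determinant one.

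### 2.1. Smoothed sections

Let $G_A=(1+\nabla_A^*\nabla_A)^{-1}:L^8(E_m)\to L^8_2(E_m)$. It depends smoothly on $A$. By Kato's inequality, $|G_A\phi|\le(1+\Delta)^{-1}|\phi|$. Hence, with $C$ independent of $A$ and $m$,
$$\|G_A\phi\|_{L^\infty}\le C\|\phi\|_{L^4},\qquad \|\nabla_AG_A\phi\|_{L^2}\le\|\phi\|_{L^2}.\tag{2}$$

Choose countable $C^0$-dense sets of smooth functions $f$ and of smooth sections $u$ of $(S^+)^*$. Enumerate as $\Xi_1,\Xi_2,\dots$ all finite $\mathbb Q[i]$-linear combinations of the expressions
$$G_Af_rG_A\cdots f_1G_A(u\Phi),\qquad r\ge0 .$$
Each $\Xi_j(A,\Phi)$ is a section of $E_m$. It is gauge equivariant and complex linear in $\Phi$.

**Lemma 5.** *Let $H\subset E_m$ be the smallest $A$-parallel subbundle such that $\Phi$ is a section of $S^+\otimes H$. At every $x\in X$, the vectors $\Xi_j(A,\Phi)(x)$ form a dense subset of $H_x$.*

*Proof.* All $\Xi_j$ are sections of $H$. Let $\mathcal M$ be the $L^2$-closed span of the sections $f\Xi_j$, and let $\Pi$ be the orthogonal projection onto it. The space $\mathcal M$ is invariant under multiplication by functions and under the self-adjoint operator $G_A$. So $\Pi$ is a measurable field of projections that commutes with $G_A$.

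It follows that $\Pi$ preserves $L^2_1$, which is the range of $G_A^{1/2}$, and is symmetric for the Dirichlet form. Thus $\Pi$ is of class $L^2_1$, and for smooth $\phi,\psi$,
$$\int\langle(\nabla_A\Pi)\phi,\nabla_A\psi\rangle=\int\langle\nabla_A\phi,(\nabla_A\Pi)\psi\rangle .$$
Apply this to $(f\phi,\psi)$ and to $(\phi,f\psi)$, with $f$ real, and subtract. The result is $\int\langle(\nabla_{\operatorname{grad}f}\Pi)\phi,\psi\rangle=0$. So $\Pi$ is parallel.

Since $G_A(u\Phi)\in\mathcal M$ and $G_A$ is injective, $u\Phi\in\mathcal M$. Therefore $\mathcal M=L^2(H)$. The $\Xi_j$ thus span $H$ almost everywhere, and the $f\Xi_j$ span a dense subspace of $L^8(H)$. Applying $G_A$ shows that the $\Xi_j$ are dense in $L^8_2(H)\subset C^0(H)$. ∎

### 2.2. The equations

Put $\Theta_j=(\Xi_j\Xi_j^*)_0/(1+|\Xi_j|^2)$, where the subscript denotes the trace-free part. Choose constants $C_j\ge1$ with two properties:

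* $\|\Xi_j\|_{L^\infty}\le C_j\|\Phi\|_{L^4}$ for all configurations. This is possible by (2).
* For $m\le j$, $C_j$ bounds $\Xi_j$, $\Theta_j$ and their first $j$ derivatives, as maps to $L^8_2$, on the ball of radius $j$ about a fixed configuration on $E_m$.

Let $\mathcal P$ be the separable Banach space of sequences $\omega=(\eta_j,\theta_j)$, with $\eta_j\in L^8(i\,\mathfrak{su}(S^+))$ and $\theta_j\in L^8(S^-)$, such that
$$\|\omega\|=\sum_j C_j\big(\|\eta_j\|_{L^8}+\|\theta_j\|_{L^8}\big)<\infty .$$
Our equations, abbreviated $\mathcal F_\omega(A,\Phi)=0$, are
$$\rho(F_A^+)_0=(\Phi\Phi^*)_{00}+\sum_j\eta_j\otimes\Theta_j,\qquad D_A\Phi=\sum_j\theta_j\otimes\Xi_j .\tag{3}$$
The subscript $00$ denotes the part that is trace-free in both factors. Clifford multiplication $\rho$ is normalized so that $D_A^*D_A-\nabla_A^*\nabla_A-\rho(F_A^+)_0$ is a bundle endomorphism independent of $A$.

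For $\omega=0$ these are the usual $SO(3)$-monopole equations. The perturbation is a smooth map to $L^8$. Its derivative in $(A,\Phi)$ is compact, since $L^8_2\to C^0$ is compact. So it changes neither indices nor orientations.

The circle acts on solutions by multiplying $\Phi$. On gauge equivalence classes this action factors through $\mathbb T=S^1/\pm1$. Call a solution an *instanton*, *abelian* or *full* according as $H$ has rank $0$, $1$ or $2$.

Instantons are exactly the anti-self-dual connections, whatever $\omega$ is. Abelian and full solutions have trivial gauge stabilizer. The group $\mathbb T$ acts freely on classes of full solutions, because a parallel gauge transformation $g$ with $g\Phi=z\Phi$ equals $z$ on $H$.

### 2.3. Compactness

An *ideal solution of level $m$* is a gauge class of solutions on $E_m$ together with a point of $\operatorname{Sym}^mX$. We use the usual metrizable Uhlenbeck topology [DK, §4.4.1]. Convergence means convergence of the curvature measures, together with $L^8_{1,\rm loc}$ convergence up to gauge away from the bubble points.

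**Lemma 6.** *The space of ideal solutions with $\omega$ in a compact subset of $\mathcal P$ is compact. It has finitely many nonempty levels.*

*Proof.* Write $Q$ and $R$ for the first and second sums in (3). Then $\|Q\|_{L^8}\le C$ and $\|R\|_{L^8}\le C\|\Phi\|_{L^4}$. The singular value decomposition of $\Phi$ gives
$$\langle(\Phi\Phi^*)_{00}\Phi,\Phi\rangle=|(\Phi\Phi^*)_{00}|^2\ge\tfrac14|\Phi|^4 .$$
The Weitzenböck formula now yields
$$\|\nabla_A\Phi\|_{L^2}^2+\tfrac14\|\Phi\|_{L^4}^4\le C\|\Phi\|_{L^4}^2 .$$
So $\Phi$ is bounded in $L^4$, and so is $g=1+|Q|+|R|^2$.

Put $v=\max(1,|\Phi|)$. Test the weak Weitzenböck formula against $|\Phi|^{2k}\Phi$ and discard the nonnegative quartic term. This gives
$$\int|\Phi|^{2k}|\nabla_A\Phi|^2\le C(k+1)^2\int g\,v^{2k+2}.$$
The Kato, Sobolev and Hölder inequalities turn this into
$$\|v^{k+1}\|_{L^4}^2\le C(k+1)^4\|v^{k+1}\|_{L^{8/3}}^2 .$$
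Iterating with $k+1=(3/2)^r$, $r\ge1$, bounds $\Phi$ in $L^\infty$. Hence $F_A^+$ is bounded in $L^8$. The Chern–Weil formula then bounds both $m$ and $\|F_A\|_{L^2}$.

Uhlenbeck's compactness argument needs only these bounds; see [U1], [DK, §4.4], and [K] for its use with nonlocal perturbations. Indeed, in Coulomb gauge on a ball of small energy, the equations $d^*a=0$ and $d^+a+(a\wedge a)^+=F^+$ give interior bounds on $a$ successively in $L^3_1$, $L^6_1$ and $L^8_1$.

So, given a sequence of solutions, we may pass to a subsequence in which the parameters converge and, after gauge transformations, $(A_k,\Phi_k)$ converges weakly in $L^8_{1,\rm loc}$ off a finite set. By removal of singularities for finite-energy connections [U2] and elliptic regularity, the limit $A$ extends as an $L^8_1$ connection on a bundle over $X$. The limit $\Phi$ is bounded, with $\nabla_A\Phi\in L^2$ and $D_A\Phi\in L^8$. So it too extends in $L^8_1$.

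We must check that the nonlocal terms pass to the limit. Suppose $\phi_k$ is uniformly bounded and converges to $\phi$ locally uniformly off the finite set. By (2) and interior estimates, a subsequence of $G_{A_k}\phi_k$ converges in the same sense to a bounded section $\xi$. It satisfies $\nabla_A\xi\in L^2$, and $(1+\nabla_A^*\nabla_A)\xi=\phi$ off the finite set. Points have zero capacity, so $\xi=G_A\phi$.

By induction, every $\Xi_j(A_k,\Phi_k)$ converges to $\Xi_j(A,\Phi)$ in this sense. By dominated convergence, $Q$ and $R$ converge in $L^8_{\rm loc}$. Thus the limit solves (3), and elliptic estimates make the convergence strong in $L^8_{1,\rm loc}$.

Finally, $|F^+|^2$ does not concentrate. So the energy lost at each point is a Chern–Weil integer multiple of the basic instanton energy, exactly as for instantons. ∎

### 2.4. Abelian solutions

An abelian configuration determines a splitting $E_\ell=L\oplus L'$ with $L=H$, and hence a spin$^c$ structure $s=s_0\otimes L$. We have
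$$c_1(\operatorname{Hom}(L,L'))=\Lambda-K_s,\qquad (K_s-\Lambda)^2=p_1+4\ell .\tag{4}$$
The gauge classes of abelian configurations of type $s$ form $\mathcal B_s$. On this space, (3) restricts to a Fredholm equation $\mathcal F^s_\omega=0$ of index $d(s)$, with values in $L^8\big(i\,\mathfrak{su}(S^+)\oplus (S^-\otimes L)\big)$. For $\omega=0$ this is the Seiberg–Witten equation perturbed by a fixed self-dual form.

Let $M_s(\omega)$ be the zero set. Abelian connections with $F^+$ bounded in $L^8$ do not bubble. Their spinors cannot tend to zero, because there are no reducible instantons. So the spaces $M_s(\omega)$ form a proper family over $\mathcal P$. The homotopy $t\omega$ then shows that a regular $M_s(\omega)$ represents the Seiberg–Witten class in $H_{d(s)}(\mathcal B_s)$.

Over a compact subset of $\mathcal P$ only finitely many $s$ occur. Indeed, the self-dual part of $K_s-\Lambda$ is bounded, and $(K_s-\Lambda)^2\ge p_1$.

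## 3. Making the non-basic moduli spaces bound

The equations are affine in $\omega$. By Lemma 5 and compactness of $X$, finitely many $\Xi_j$ span $H$ everywhere. Likewise, finitely many $\Theta_j$ span $i\,\mathfrak{su}(E_m)$ at a full configuration, and span its diagonal part at an abelian one. This proves:

**(∗)** *The $\omega$-derivative of $\mathcal F$ at any full configuration is onto, and so is the $\omega$-derivative of $\mathcal F^s$ at any point of $\mathcal B_s$. Locally these derivatives have continuous right inverses.*

It is important that (∗) holds at configurations that are not solutions.

By (∗) and the Sard–Smale theorem, choose $\omega_0$ so that all full moduli spaces and all $M_s(\omega_0)$ are regular. Then choose a generic sequence $v_1,v_2,\ldots\in\mathcal P$, and put $V_\nu=\operatorname{span}(v_1,\dots,v_\nu)$. We require that:

* the $v_k$ are linearly independent and have dense span;
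* for every $\nu$, all full and abelian moduli spaces parametrized by $\omega_0+V_\nu$ are regular.

Both conditions are residual. For the second, note that $\omega_0+\sum y_kv_k$ is a submersive function of $(v_k)$ whenever $y\neq0$. The space
$$R_s(\nu)=\{(y,x)\in V_\nu\times\mathcal B_s:\ \mathcal F^s_{\omega_0+y}(x)=0\}$$
is then an oriented manifold of dimension $\nu+d(s)$, and it is proper over $V_\nu$.

**Lemma 7.** *If $s$ is not basic, then $M=M_s(\omega_0)$ is null-homologous in $R_s(\nu)$ for all large $\nu$.*

*Proof.* Since $[M]=0$ in $H_*(\mathcal B_s)$, there is a compact set $C\subset\mathcal B_s$ containing $M$ with $[M]=0$ in $H_*(C)$. It suffices to extend the inclusion $M\to R_s(\nu)$ continuously over $C$.

Patch the right inverses in (∗) by a partition of unity, obtaining $J_x$ for $x\in C$. Put
$$\omega(x)=\omega_0-J_x\mathcal F^s_{\omega_0}(x).$$
Then $\mathcal F^s_{\omega(x)}(x)=0$ on $C$, and $\omega(x)=\omega_0$ on $M$.

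It remains to move the parameters into a finite-dimensional space. The linearization in $x$ is Fredholm, $\bigcup V_\mu$ is dense, and $C$ is compact. So for some $\mu$, the linearization on $T_x\mathcal B_s\oplus V_\mu$ is onto at every $(\omega(x),x)$. Choose right inverses continuously over $C$, and apply the implicit function theorem in the slices centered at the points $x$. This gives $\epsilon>0$ and continuous maps $x'(x,b)\in\mathcal B_s$ and $v(x,b)\in V_\mu$, defined for $x\in C$ and $b\in\mathcal P$ with $\|b\|<\epsilon$, such that
$$\mathcal F^s_{\omega(x)+b+v(x,b)}\big(x'(x,b)\big)=0,\qquad x'(x,0)=x,\qquad v(x,0)=0 .$$

For large $\nu\ge\mu$, a partition of unity gives a continuous map $r:C\to V_\nu$, zero on $M$, such that $b(x)=\omega_0+r(x)-\omega(x)$ has norm less than $\epsilon$. The required extension is
$$x\longmapsto\big(r(x)+v(x,b(x)),\ x'(x,b(x))\big).\qquad∎$$

Only finitely many $M_s(\omega_0)$ are nonempty. So we can choose one $\nu\geq1$ that works for all non-basic $s$. Choose also an open ball $P\subset V_\nu$ about $0$ over which all the null-homologies lie.

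Let $R_s$ be the part of $R_s(\nu)$ over $P$. Write $\pi$ for any projection to $P$, and let $o$ generate $H^\nu_c(P)$. The class $\pi^*o\in H_c^\nu(R_s)$ is Poincaré dual to the regular fiber $M_s(\omega_0)$. Hence
$$\pi^*o=0\ \text{ in }H^\nu_c(R_s)\quad\text{for every non-basic }s.\tag{5}$$

## 4. The vanishing relation

**Proposition 8.** *Suppose every basic $s$ satisfies $(K_s-\Lambda)^2\le p_1$, with $d(s)=0$ in case of equality. Let $i\ge0$ satisfy $\delta<i<N$. Then for all $h_1,\dots,h_i\in H_2(X;\mathbb Z)$,*
$$\sum_{\substack{s\ \mathrm{basic}\\ (K_s-\Lambda)^2=p_1}}\varepsilon(s)\,SW_X(s)\prod_{j=1}^i\langle K_s-\Lambda,h_j\rangle=0 .$$

*Proof.* Let $Z$ be the quotient by $\mathbb T$ of the space of ideal solutions parametrized by $\omega_0+P$. It is proper over $P$ by Lemma 6. Its abelian locus is a finite disjoint union of closed sets
$$Z_s=R_s\times\operatorname{Sym}^{\ell}X,$$
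with $\ell$ given by (4). Let $Y\subset Z$ be the open complement, consisting of the full solutions and the instantons.

**Step 1: line bundles.** Represent $h_1,\dots,h_i$ by connected embedded surfaces $\Sigma_j$ in general position. Let $Y_j\subset Y$ be the open set where no bubble point lies on $\Sigma_j$. On $Y_j$ we have the determinant line bundle $\mathcal L_j$ of the Dirac operator of $\Sigma_j$ coupled to the complexified adjoint bundle [DK, §5.2]. It descends to $Y_j$ because all stabilizers there act trivially on the adjoint bundle.

For $i<j\le N-1$, let $Y_j$ be the full locus, and let $\mathcal L_j$ be the line bundle associated with the free $\mathbb T$-action.

Stratify $Y$ by the type of solution, the level, the multiplicities of the bubble points, and the surfaces on which each bubble point lies. This gives finitely many smooth strata. Order them first by decreasing level, then with instantons before full solutions, then by increasing dimension. Every initial union of strata is closed, and each $Y_j$ is a union of strata.

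Choose continuous sections $\sigma_j$ of $\mathcal L_j$ over $Y_j$ such that, on each stratum, the sections defined there are smooth and jointly transverse to zero. This is done by induction. First extend continuously over the next stratum. Then make a smooth transverse approximation, with error tending to zero at the earlier strata.

Let $W\subset Y$ be the closed set of points at which every section that is defined vanishes.

**Step 2: dimensions.** Consider a stratum of level $m$ on which exactly $a$ of the surfaces contain a bubble point. The bubble points vary in dimension at most $4m-2a$.

If the stratum consists of full solutions, $W$ meets it in dimension at most
$$\nu+(2N-6m-1)+(4m-2a)-2(N-1-a)=\nu+1-2m .$$
If it consists of instantons, the bound is
$$\nu+(2\delta-8m)+(4m-2a)-2(i-a)\le\nu-2 .$$

Let $W_0\subset W$ be the open set of full solutions of level $0$. It is a $(\nu+1)$-manifold, oriented by Donaldson's orientation [D] and the complex structure on spinors. Its complement in $W$ is closed, and is filtered by manifolds of dimension at most $\nu-1$. In compactly supported Čech cohomology we therefore have an integration map
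$$\textstyle\int:\ H_c^{\nu+1}(W)\cong H_c^{\nu+1}(W_0)\longrightarrow\mathbb Z .$$

**Step 3: the contributions sum to zero.** The set $\overline W=W\cup\bigcup_sZ_s$ is closed in $Z$, so it is proper over $P$. Apply the exact sequence
$$H_c^\nu(\overline W)\longrightarrow\bigoplus_sH_c^\nu(Z_s)\xrightarrow{\ \partial\ }H_c^{\nu+1}(W)$$
to the class $\pi^*o\in H^\nu_c(\overline W)$. It gives
$$\sum_s I_s=0,\qquad\text{where } I_s=\int\partial\big(\pi^*o|_{Z_s}\big).$$

The projection $Z_s\to P$ factors through the proper map $Z_s\to R_s$. By (5), **$I_s=0$ for every non-basic $s$, at every level.**

**Step 4: the basic contributions.** By hypothesis, any basic $s$ that occurs has level $0$ and $d(s)=0$. Represent $o$ by a class supported in a small ball $P'$ about $0$. Over $P'$, the space $R_s$ has one sheet for each $x\in M_s(\omega_0)$.

At such a point $x$, write $E=L\oplus L'$. Multiplication by $z\in S^1$, followed by the gauge transformation $\operatorname{diag}(z^{-1},z)$, fixes the configuration. The deformation complex splits into two parts:

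* the abelian complex, which is acyclic;
* a complex of $\operatorname{Hom}(L,L')$-valued forms and $L'$-valued spinors, on which $z^2\in\mathbb T$ acts by scalar multiplication.

So the sheet has an equivariant Kuranishi model $\kappa:P'\times H^1\to H^2$, defined near $P'\times0$. Here $H^1$ and $H^2$ have weight one, and $\dim_{\mathbb C}H^1-\dim_{\mathbb C}H^2=N$.

Up to a universal sign, the contribution of the sheet to $I_s$ is the degree of the map $(y,\xi)\mapsto(y,|\xi|)$ on the nearby part of $W_0$. For generic $y$ and small generic $\epsilon$, the link $\{\kappa(y,\xi)=0,\ |\xi|=\epsilon\}/\mathbb T$ is the zero set of a transverse section of $\mathcal O(1)\otimes H^2$ over $\mathbb P(H^1)$. With its complex orientation it is homologous to a linear $\mathbb{CP}^{N-1}$. The degree is the integral of $\prod_jc_1(\mathcal L_j)$ over this link.

For $j\le i$, the equivariant bundle $\mathcal L_j$ extends over $x$. The summands $\operatorname{Hom}(L,L')^{\pm1}$ of the adjoint bundle have weights $\pm1$, and Dirac indices $\pm\langle\Lambda-K_s,h_j\rangle$ on $\Sigma_j$. So $\mathcal L_j$ has weight $2\langle\Lambda-K_s,h_j\rangle$ at $x$. The remaining $\mathcal L_j$ have weight one. The sheet therefore contributes
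$$\pm\,2^i\prod_{j=1}^i\langle K_s-\Lambda,h_j\rangle .$$

Up to a universal factor, this sign is a product of two signs. One is the Seiberg–Witten sign of $x$. The other compares the fixed orientation of the instanton determinant line with the orientation defined by the reduction $L\oplus L'$. For two reductions with first summands $L_1$ and $L_2$, those orientations differ by $(-1)^{(c_1(L_1)-c_1(L_2))^2}$; see [D] and [KM, §2(ii)]. Hence
$$I_s=\pm\,2^i\,\varepsilon(s)\,SW_X(s)\prod_j\langle K_s-\Lambda,h_j\rangle,$$
with a sign independent of $s$. Step 3 completes the proof. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** We may assume that $X$ has a basic class. Let $\hat X=X\#\overline{\mathbb{CP}}{}^2$. Throughout, $\chi$, $c$ and $\sigma$ refer to $X$. By (F2), $\hat X$ has simple type, with basic classes $K_s\pm e$ and invariants $SW_X(s)$. The two classes $K_s\pm e$ have opposite signs $\varepsilon$.

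Given $\Lambda\in H^2(\hat X)$ with $\Lambda\cdot e$ even, let $s_0$ be a basic structure on $\hat X$ that maximizes $(K_{s_0}-\Lambda)^2$. Take $E=\mathbb C\oplus L'$ with $c_1(L')=\Lambda-K_{s_0}$. Then $c_1(E)$ is odd on the exceptional sphere, and $p_1$ equals the maximum. So Proposition 8 applies to $\hat X$.

(a) Take $\Lambda\in H^2(X)$ orthogonal to the basic classes of $X$. All basic classes of $\hat X$ attain the maximum $p_1=c-1+\Lambda^2$. By (1),
$$\delta=1-c-3\chi-\Lambda^2,\qquad n=2\chi+\tfrac12\Lambda^2,\qquad 2N=\delta+\chi-c+1 .$$

Let $0\le k\le\chi-c-3$. By abundance, $\Lambda^2$ can be any even integer, so we can arrange $\delta\in\{k-1,k\}$. Then $2N\ge2k+3$, and hence $\delta<k+1<N$.

Apply Proposition 8 to $k$ copies of $h\in H_2(X)$ and one copy of $e$. The terms for $K_s+e$ and $K_s-e$ are equal, so
$$\sum_s\varepsilon(s)\,SW_X(s)\langle K_s-\Lambda,h\rangle^k=0 .$$
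Thus $\exp(-\langle\Lambda,h\rangle)\,S_X(h)$ vanishes to order at least $\chi-c-2$. So does $S_X$.

(b) Let $m\ge2$ be the largest even integer with $m(m-1)\le4\chi-4$, and take $\Lambda=me$. Exactly the classes $K_s+e$ attain the maximum $p_1=c-(m-1)^2$. Now
$$n=2\chi-\tfrac12m(m-1)\ge2,\qquad N=\tfrac12(m-1)(m-2)-\chi-c .$$

If $N\geq1$, Proposition 8 applies with $i=N-1$, because $n\ge2$. For $0\le k<N$, insert $k$ copies of $h\in H_2(X)$ and $N-1-k$ copies of $e$. Each copy of $e$ contributes the same nonzero factor $m-1$. Hence $\operatorname{ord}S_X\ge N$. This inequality is trivial if $N\le0$.

Maximality of $m$ gives $(m+2)(m+1)\ge4\chi-2$, so $N\ge\chi-c-1-3m$. Finally, $m\le2\sqrt\chi+\frac12$. ∎

**Proof of Theorem 1.** Let $b\geq1$ be the number of basic classes. The series $S_X$ is a combination of $b$ distinct exponentials with nonzero coefficients. Restricting to a generic line and using the Vandermonde determinant gives $\operatorname{ord}S_X\le b-1$.

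Suppose $b<\min\{2\chi-1,\chi-c-1\}$. We show that $X$ is abundant, which contradicts Theorem 2(a).

Let $B$ be the primitive sublattice of $\mathbb L=H^2(X;\mathbb Z)$ rationally spanned by the basic classes, and let $r$ be its rank. By conjugation symmetry, $2r\le b<2\chi-1=b^+$. Also $b^-=10\chi-c-1>b^+$. By the classification of indefinite unimodular forms, $\mathbb L$ contains a primitive isotropic sublattice $I$ of rank $2r+1$.

The sublattice $I'=I\cap B^\perp$ is primitive, of rank at least $r+1$. So the map $I'\to \mathbb L/B$ is nonzero modulo every prime. By the Smith normal form, some $x\in I'$ has primitive image in $\mathbb L/B$. Since $B^\perp=(\mathbb L/B)^*$, there is $y\in B^\perp$ with $x\cdot y=1$.

The lattice $B^\perp$ is even, because $B$ contains a characteristic class. So $x$ and $y$ span a hyperbolic plane, as required.

If there is one basic class up to sign, then $b\le2<2\chi-1$. Hence $\chi-c-1\le2$. ∎

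## 6. Cyclic covers

The next result improves the Mariño–Moore–Peradze bound by two. It is sharp for relatively minimal elliptic surfaces with $\chi>0$ over a torus.

**Theorem 9.** *Let $Y$ be admissible. Suppose that for infinitely many primes $p$ it has a connected regular $p$-fold cover of simple type. Then $\operatorname{ord}S_Y\ge\chi(Y)-c(Y)$.*

We need a congruence of a known kind (compare [N]). We include a proof in order to control the signs.

**Lemma 10.** *Let $\varpi:\tilde Y\to Y$ be a connected regular cover with group $\Gamma$ of odd prime order $p$. Let $f$ be a $\Gamma$-invariant integer-valued function on the spin$^c$ structures of $\tilde Y$. Then*
$$\sum_{d(\tilde s)=0}f(\tilde s)\,SW_{\tilde Y}(\tilde s)\equiv\pm\sum_{d(s)=0}f(\varpi^*s)\,SW_Y(s)\pmod p .$$

*Proof.* Pull back a generic metric and a generic perturbing 2-form from $Y$. There are no reducibles upstairs. Indeed, averaging over $\Gamma$ shows that a reducible would force the harmonic part of the perturbing form into a countable subset of $H^+(Y)$.

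The group $\Gamma$ acts on the union of the moduli spaces of $\tilde Y$. An irreducible configuration has no automorphisms, so a fixed gauge class descends uniquely to $Y$. Also $d(\varpi^*s)=p\,d(s)$. So the fixed solutions of expected dimension zero correspond exactly to the finitely many such solutions on $Y$.

At a fixed solution, the linearization is the sum of the invertible linearization $D$ on $Y$ and of $(p-1)/2$ complex operators $D\otimes_{\mathbb R}\mathbb C_\zeta$. Here $\mathbb C_\zeta$ is the flat line bundle of a nontrivial character of $\Gamma$. Each of these complex operators has index zero.

A small equivariant finite-rank perturbation, vanishing on the fixed configurations, therefore makes all fixed solutions regular. A further equivariant perturbation, supported where $\Gamma$ acts freely, makes the other solutions regular. Since $p$ is odd, $\Gamma$ preserves the homology orientation. So each free orbit contributes a multiple of $p$.

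It remains to compare the signs of a fixed solution on $\tilde Y$ and on $Y$. They agree if the extra summands are oriented by the complex structures of the $\mathbb C_\zeta$. On forms, this convention differs from the standard one by a sign independent of $s$. On spinors it differs, for each $\zeta$, by conjugating one twisted Dirac operator. That operator has index $(c-\sigma)/8=\chi(Y)$, so this sign is also independent of $s$. ∎

**Proof of Theorem 9.** Write $\chi,c$ for the invariants of $Y$. Fix $h\in H_2(Y;\mathbb Z)$ and an integer $0\le j<\chi-c$. Let $\tilde Y$ be one of the given covers, and let $\tilde h$ be the transfer of $h$. The function
$$f(\tilde s)=\varepsilon(\tilde s)\binom{\langle K_{\tilde s},\tilde h\rangle}{pj}$$
is integer-valued and $\Gamma$-invariant, where $\varepsilon$ is based at $\varpi^*s_*$.

The binomial coefficient is a polynomial of degree $pj$ in $\langle K_{\tilde s},\tilde h\rangle$. For large $p$, Theorem 2(b) gives
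$$\operatorname{ord}S_{\tilde Y}\ge p(\chi-c)-6\sqrt{p\chi}-3>pj .$$
So the left side of the congruence in Lemma 10 is zero.

On the right side we use three identities:
$$\varepsilon(\varpi^*s)=\varepsilon(s),\qquad \langle K_{\varpi^*s},\tilde h\rangle=p\langle K_s,h\rangle,\qquad \binom{px}{pj}\equiv\binom xj\pmod p .$$
They show that the integer
$$\sum_{d(s)=0}\varepsilon(s)\,SW_Y(s)\binom{\langle K_s,h\rangle}{j}$$
is divisible by infinitely many primes. It is therefore zero. The polynomials $\binom xj$ with $j<\chi-c$ span all polynomials of degree less than $\chi-c$, and the theorem follows. ∎

**Proposition 11.** *Let $Y$ be admissible with $b_1=1$. Suppose it contains an embedded torus $T$ of square zero with $[T]\ne0$ in $H_2(Y;\mathbb Q)$. Then $Y$ has simple type, and $\operatorname{ord}S_Y\ge\chi-c$.*

*Proof.* Every $d(s)$ is even. Since $b_1=1$, the group $H^{d(s)}(\mathcal B_s)$ is generated by a power of $U$.

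Suppose $s$ is basic with $d(s)\ge2$. By (F1), $K_s\cdot T=0$. On the blow-up, the structure with Chern class $K_s+3e$ is basic by (F2). It pairs to $3$ with the torus $T-e$, which has square $-1$. By (F3), the structure with Chern class $K_s+2T+e$ is basic.

By (F2) again, $s+T$ is basic on $Y$, and it has the same dimension as $s$. Iterating produces infinitely many basic structures, contradicting (F1). So $Y$ has simple type.

Let $Y_\infty$ be the infinite cyclic cover, with deck transformation $t$, and let $Y_p$ be the associated $p$-fold cover. Since $b_1(Y)=1$, the Wang sequence shows that $t-1$ is onto on the finitely generated $\mathbb Q[t^{\pm1}]$-module $H_1(Y_\infty;\mathbb Q)$. So this module is finite-dimensional, and $t^p-1$ is invertible on it for all but finitely many primes $p$.

For those primes, $b_1(Y_p)=1$. A component of the preimage of $T$ is a rationally essential torus of square zero. So $Y_p$ has simple type by the first part, and Theorem 9 applies. ∎

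## 7. Surgery on null-homologous tori

**Proof of Theorem 3.** First suppose there is one torus, with exterior $M$. Since the torus is rationally null-homologous, $H_1(M)/\mathrm{Tors}\cong\mathbb Z$. Let $\varphi:H_1(\partial M)\to\mathbb Z$ be the induced map, which is nonzero. All fillings $X_a$ are admissible, with the same $\chi$ and $c$. Since $H_1(X_a)=H_1(M)/\langle a\rangle$, there are two cases.

* Suppose $\varphi(a)\ne0$. Then $|H_1(X_a)|=|\varphi(a)|\cdot|\mathrm{Tors}\,H_1(M)|$, and the core torus is rationally null-homologous. The space $H_2(X_a;\mathbb Q)$ is the quotient of $H_2(M;\mathbb Q)$ by the radical of its intersection form. This defines the natural isometry.
* Suppose $\varphi(a)=0$. Then $b_1(X_a)=1$. A multiple of $a$ bounds in $M$, so the core torus has nonzero intersection number with some closed surface. Proposition 11 gives $\operatorname{ord}S_{X_a}\ge\chi-c$.

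By (F1), only structures $s$ whose Chern class vanishes on the core torus contribute to $S_{X_a}$. For these, $K_s$ and all differences $s-s'$ lift to $H^2(M,\partial M)$. Their squares therefore depend only on their restrictions to $M$.

Choose the reference structures $s_*$ on the various $X_a$ to have Chern class zero on the core and the same restriction to $M$. Then $d(s)$ and $\varepsilon(s)$ depend only on $s|_M$. By (F4), the pullback of $S_{X_a}$ to $H_2(M;\mathbb R)$ is a linear function of $a$.

Its part of degree less than $\chi-c$ vanishes for primitive $a\in\ker\varphi$, by the second case above. Such vectors span $\ker\varphi$. So that part equals $\varphi(a)$ times a fixed polynomial. Dividing by $|H_1(X_a)|$ proves the theorem for one torus.

Now suppose there are $k$ tori. Their exterior has $b_1=k$. A filling $(a_1,\dots,a_k)$ has $b_1=0$ exactly when $\det(a_1,\dots,a_k)\neq0$, the determinant being taken in the rational first homology of the exterior.

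Let $a$ and $a'$ be the fillings that give $X$ and $X'$. Choose primitive slopes $g_1,\dots,g_k$ such that
$$\det(g_1,\dots,g_j,a_{j+1},\dots,a_k)\ne0\quad\text{and}\quad\det(g_1,\dots,g_j,a'_{j+1},\dots,a'_k)\ne0$$
for every $j$. This is possible because each determinant is a nonzero multihomogeneous polynomial in $g$.

We can now pass from $a$ to $g$ to $a'$, changing one slope at a time. Each step is a surgery on one rationally null-homologous torus, between manifolds with $b_1=0$. The first case applies to each step. ∎

**Proof of Corollary 4.** If a torus in a closed manifold $X$ is null-homologous, its exterior has first homology $H_1(X)\oplus\mathbb Z$. So surgery on it never decreases $b_1$. When $H_1$ stays finite, the surgery multiplies $|H_1|$ by a positive integer.

Consequently, in a sequence of such surgeries that ends at a simply connected manifold, every term has $H_1=0$. At each step, both integral lattices are the quotient of $H_2(M;\mathbb Z)$ by its radical. By Theorem 3, $\tau$ is preserved up to sign and an integral isometry.

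(a) For odd $q$, the manifold $E(n)_q$ is simply connected and has the intersection form of $E(n)$. So these manifolds are homeomorphic by Freedman's theorem. They have $\chi-c=n$. Let $f$ be the primitive class of the multiple fiber. By [FS1],
$$S_{E(n)_q}=\pm\frac{(2\sinh qf)^{n-1}}{2\sinh f},\qquad\text{so}\qquad\tau(E(n)_q)=\pm2^{n-2}q^{n-1}f^{n-2}.$$
The greatest common divisor of the values of $\tau$ on integral classes is $2^{n-2}q^{n-1}$. This number determines $q$.

(b) Here $\chi-c=k+2$. By (F2), the series of $K3\,\#\,k\overline{\mathbb{CP}}{}^2$ is $\pm\prod_j2\sinh e_j$. So $\tau=\pm2^ke_1\cdots e_k\ne0$. The Seiberg–Witten invariants of $3\mathbb{CP}^2\#(19+k)\overline{\mathbb{CP}}{}^2$ vanish, so there $\tau=0$. ∎

## References

[BS] R. İ. Baykur and N. Sunukjian, *Round handles, logarithmic transforms and smooth 4-manifolds*, J. Topol. 6 (2013).

[D] S. K. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

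[DK] S. K. Donaldson and P. B. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[FKLM] P. Feehan, P. Kronheimer, T. Leness and T. Mrowka, *PU(2) monopoles and a conjecture of Mariño, Moore, and Peradze*, Math. Res. Lett. 6 (1999); arXiv:math/9812125.

[FL1] P. Feehan and T. Leness, *PU(2) monopoles. I: Regularity, Uhlenbeck compactness, and transversality*, J. Differential Geom. 49 (1998).

[FL2] P. Feehan and T. Leness, *PU(2) monopoles. II: Top-level Seiberg–Witten moduli spaces and Witten's conjecture in low degrees*, J. Reine Angew. Math. 538 (2001).

[FL3] P. Feehan and T. Leness, *The SO(3) monopole cobordism and superconformal simple type*, Adv. Math. 356 (2019); arXiv:1408.5307.

[FPS] R. Fintushel, J. Park and R. Stern, *Rational surfaces and symplectic 4-manifolds with one basic class*, Algebr. Geom. Topol. 2 (2002); arXiv:math/0202195.

[FS1] R. Fintushel and R. Stern, *Rational blowdowns of smooth 4-manifolds*, J. Differential Geom. 46 (1997).

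[FS2] R. Fintushel and R. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

[FS3] R. Fintushel and R. Stern, *Nonsymplectic 4-manifolds with one basic class*, arXiv:math/9907179.

[K] P. B. Kronheimer, *Four-manifold invariants from higher-rank bundles*, J. Differential Geom. 70 (2005).

[KM] P. B. Kronheimer and T. S. Mrowka, *Embedded surfaces and the structure of Donaldson's polynomial invariants*, J. Differential Geom. 41 (1995).

[MMP] M. Mariño, G. Moore and G. Peradze, *Four-manifold geography and superconformal symmetry*, arXiv:math/9812042.

[MMS] J. Morgan, T. Mrowka and Z. Szabó, *Product formulas along $T^3$ for Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997).

[N] N. Nakamura, *A free $\mathbb Z_p$-action and the Seiberg–Witten invariants*, J. Korean Math. Soc. 39 (2002).

[OS] P. Ozsváth and Z. Szabó, *The symplectic Thom conjecture*, Ann. of Math. 151 (2000).

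[PT] V. Pidstrigach and A. Tyurin, *Localisation of the Donaldson's invariants along Seiberg–Witten classes*, arXiv:dg-ga/9507004.

[S] R. Stern, *Will we ever classify simply-connected smooth 4-manifolds?*, arXiv:math/0502164.

[T] C. H. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).

[U1] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).

[U2] K. Uhlenbeck, *The Chern classes of Sobolev connections*, Comm. Math. Phys. 101 (1985).
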